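\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\bz}{\mathbf z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ngl}{O(N^{-\infty})}

\title[Central limit theorem for Coulomb and gravitational particles]{Central limit theorem for three-dimensional Coulomb and gravitational particles with velocity noise}
\author{Claude}
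\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ point particles in $\R^3$ that obey Newton's equations with the exact Coulomb or gravitational force in the mean field scaling, with independent Brownian noises acting on the velocities. We compare their empirical measure with the solution of the Vlasov--Poisson--Fokker--Planck equation. For independent initial data and on every bounded time interval, we prove that the difference is of order $N^{-1/2}$ and that, once rescaled, it converges to the Gaussian solution of the linearized equation. There is no cut-off, and the force may have either sign. The noise may vanish like a small power of $N$, and the limit then solves the linearized Vlasov--Poisson equation. The proof estimates the fluctuations directly in a negative Sobolev space through their mild formulation. The smoothing of kinetic semigroups is used, scale by scale, to show that the singular quadratic term is negligible.
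\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the basic particle model of a plasma or of a stellar system. Particle $i$ is described by $Z^i=(X^i,V^i)\in\R^3\times\R^3$, and the particles interact through
\[
K(x)=\beta\,\frac{x}{|x|^3}\quad(x\ne0),\qquad K(0)=0 .
\]
The force is electrostatic if $\beta>0$ and gravitational if $\beta<0$. Given independent Brownian motions $B^i$ and a diffusivity $\sigma_N>0$, the system is
\begin{equation}\label{system}
dX^i_t=V^i_t\,dt,\qquad dV^i_t=F^i_t\,dt+\sqrt{2\sigma_N}\,dB^i_t,\qquad
F^i_t=\frac1N\sum_{j\ne i}K(X^i_t-X^j_t).
\end{equation}
The $Z^i_0$ are independent with density $f_0$, and independent of the $B^i$. There is a unique strong solution up to the first time $\zeta_N$ of collision or explosion.

For large $N$ the empirical measure $\mu^N_t=N^{-1}\sum_i\delta_{Z^i_t}$ should be close to the solution $f^\sigma$, with $\sigma=\sigma_N$, of the Vlasov--Poisson--Fokker--Planck equation
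\begin{equation}\label{vpfp}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=\sigma\Delta_vf,\qquad E=K*f,\qquad f|_{t=0}=f_0 .
\end{equation}
Here and below, $(\psi*m)(x)=\int\psi(x-y)\,m(dy,dw)$ for a kernel $\psi$ on $\R^3$ and a measure $m$ on $\R^6$.

In dimension three, this law of large numbers was long known only with an $N$-dependent cut-off of the force \cite{LaPi,HLP,FP}. Bresch, Jabin and Soler \cite{BJS} removed the cut-off for repulsive forces and short times, in dimension two and, for special initial laws, in dimension three. The repulsive three-dimensional case with fixed noise was recently treated by Feng and Wang \cite{FW} and by Jiang and Wu \cite{JW1,JW2}. The paper \cite{JW2} reaches arbitrary finite times.

We address the next question, which is the size and the law of the error. Does the fluctuation process
\[
\eta^N_t=\sqrt N\,\big(\mu^N_t-f^{\sigma_N}_t\big)
\]
converge to a Gaussian process governed by the linearization of \eqref{vpfp}? Theorem~\ref{main} shows that it does, for both signs of $\beta$ and on every bounded time interval.

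\smallskip
We now compare this with earlier results. For smooth forces the central limit theorem goes back to Braun and Hepp \cite{BH}. For diffusions, see the Hilbertian approach of Fernandez and M\'el\'eard \cite{FM}. For singular second order systems, Duerinckx and Jabin \cite{DJ1} proved a central limit theorem at fixed small times for square integrable forces. Their duality method \cite{DJ2} reaches the mean field limit for the two-dimensional Coulomb force, and also gives results on fluctuations. Hao, Zhang and Zhao \cite{HZZ} obtained a functional central limit theorem for forces in a kinetic Kato class, which allows singularities $|x|^{-\gamma}$ with $\gamma<1/3$. For the three-dimensional Coulomb force, the linearized equation has been derived for small perturbations of the Gibbs equilibrium \cite{DJ3}. More is known for first order systems, including point vortices \cite{WZZ} and the overdamped Coulomb gas \cite{WZ}. To our knowledge, no central limit theorem out of equilibrium was known for \eqref{system}, for either sign, even for short times and fixed noise.

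There are two obstacles. First, $K\notin L^2_{\rm loc}$. Even for independent particles, $F^i$ has infinite variance and differs from the mean field by about $N^{-1/3}$, which is much larger than the scale we wish to resolve. Second, for $\beta<0$ the energy is not bounded below, so the weights used in \cite{BJS} are not available.

\smallskip
Our starting point is the method of Hauray, Pardoux and Vuong \cite{HPV}, developed for a spatial epidemic model. They do not deduce the size of the fluctuations from sharp moment bounds on a coupling. Instead they write the fluctuation equation in mild form and estimate it directly in a negative Sobolev norm. The derivative in the interaction term is paid for by a semigroup gradient bound of order $(t-s)^{-1/2}$. This suits \eqref{system}, where close encounters spoil high moments.

In \cite{HPV} the kernels are smooth, and the quadratic term can be treated as a linear term with a smooth random coefficient. This step fails here. We replace it by three uses of the mild formulation.
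\begin{enumerate}
\item With the propagator of the linearized equation, it reduces the theorem to a bound $o(N^{-1/2})$ on the quadratic term.
\item With the propagator of $k$ particles that interact at short range, it gives $L^q$ bounds on the marginals of a stopped system.
\item With the one-particle propagator, it controls the fluctuations of the density down to the interparticle distance.
\end{enumerate}
At small scales we complement (3) by freezing the force during a very short time. The outcome is a bound of order almost $N^{-7/13}$ on the quadratic term. No law of large numbers is assumed.

Several ingredients come from elsewhere. Step (2) is a dual, stopped version of the hierarchy estimate of \cite{BJS}. Separating the near and far fields in order to extend that estimate in time appears in \cite{JW2}. The gradient bound in (3) comes from a Bismut formula of the type found in \cite{GW}. Freezing the coefficients on a short interval to exploit the last increment of the noise is a device of Fournier and Printems \cite{FoPr}.

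\smallskip
\paragraph{\bf Organisation of the paper.}
Section~\ref{s:prelim} introduces the spaces and propagators, and states the results. Section~\ref{s:tight} proves the uniform estimates and tightness, with the bound on the quadratic term deferred to Section~\ref{s:quad}. Section~\ref{s:limit} identifies the limit.

\section{Preliminaries and main result}\label{s:prelim}

We fix $T>0$, $\beta\in\R$, and a probability density $f_0$ in the Schwartz space $\cS=\cS(\R^6)$. All time variables lie in $[0,T]$.

\subsection{Preliminaries on function spaces}
We write $z=(x,v)$ and $\la z\ra=(1+|z|^2)^{1/2}$, and $B_R$ is the centered ball of radius $R$. The norm of $C^j_b$ is $\|\cdot\|_{C^j}$, and the norm of $H^{-14}=H^{-14}(\R^6)$ is $\|\cdot\|_{-14}$. Recall that $H^{14}(\R^6)\hookrightarrow C^{10}_b$.

\medskip
\paragraph{\it A weighted Sobolev space.}
As in \cite{FM,HPV}, let $H^{5,5}$ be the completion of $C_c^\infty(\R^6)$ for the norm
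\[
\|\phi\|_{5,5}^2=\sum_{|\alpha|\le5}\int|\partial^\alpha\phi|^2\la z\ra^{-10}dz,
\]
and let $\cH$ be its dual. The space $H^{5,5}$ contains every $C^5$ function whose derivatives of order at most $5$ grow at most linearly. Fix an orthonormal basis $(e_a)_{a\ge1}\subset C_c^\infty$. The Sobolev embedding on unit balls and Parseval's identity give
\begin{equation}\label{parseval}
\Pi_m(z):=\sum_{a>m}\big(e_a(z)^2+|\nabla e_a(z)|^2\big)\le C\la z\ra^{10},\qquad \Pi_m(z)\downarrow0\quad(m\to\infty).
\end{equation}

\medskip
\paragraph{\it Dyadic decomposition of the force.}
Let $\chi\in C_c^\infty(\R^3;[0,1])$ be radial, equal to $1$ on $B_1$ and to $0$ outside $B_2$. For $\lambda\in\{2,4,8,\dots\}$ put
\[
K_{\le\lambda}=\chi(D/\lambda)K,\qquad K_{>\lambda}=K-K_{\le\lambda},\qquad K_\lambda=K_{\le\lambda}-K_{\le\lambda/2}.
\]
All these kernels are odd. By homogeneity, $K_\lambda(x)=\lambda^2\mathsf k(\lambda x)$, where $\mathsf k$ is a Schwartz function with Fourier support in $\{1/2\le|\xi|\le2\}$. The potential $\beta/|x|$ decomposes in the same way, so $K_{>\lambda}=-\nabla W_{>\lambda}$ away from $0$, with $W_{>\lambda}$ even. Summing the dyadic pieces, and using $|\widehat K(\xi)|\le C/|\xi|$, we get
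\begin{equation}\label{kernels}
|K_{>\lambda}(x)|\le\frac{C}{|x|^2\la\lambda x\ra^{4}},\qquad |W_{>\lambda}(x)|\le\frac C{|x|},\qquad
\|K_{\le\lambda}\|_{H^{14}(\R^3)}\le C\lambda^{15}.
\end{equation}
In particular $\|K_{>\lambda}\|_p\le C_p\lambda^{2-3/p}$ for $1\le p<3/2$. For a Schwartz function $\psi$ on $\R^3$ we write $\psi_\lambda=\lambda^3\psi(\lambda\,\cdot)$. We fix an even Schwartz function $\Psi$ whose Fourier transform equals $1$ on $B_2$.

\subsection{The limit equation and its linearization}
We use the following theorem, due to Lions and Perthame \cite{LP} for $\sigma=0$ and to Bouchut \cite{Bo} for $\sigma>0$. For either sign of $\beta$, and for a nonnegative $f_0\in L^1\cap L^\infty$ with moments of all orders, equation \eqref{vpfp} has a global weak solution whose field is bounded on $[0,T]\times\R^3$. The next lemma is a standard consequence.

\begin{lemma}\label{l:pde}
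For each $\sigma\ge0$, equation \eqref{vpfp} has a unique solution $f^\sigma\in C([0,T],\cS)$. The map $\sigma\mapsto f^\sigma$ is continuous from $[0,\infty)$ into this space.
\end{lemma}

\begin{proof}
Put $|u|_m=\sup\la z\ra^m|u|$. If $(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v-\sigma\Delta_v)u=S$, then comparison with multiples of $\la z\ra^{-m}$ gives
\begin{equation}\label{maxp}
|u_t|_m\le C\Big(|u_0|_m+\int_0^t|S_s|_m\,ds\Big).
\end{equation}
Here $C$ depends only on $m$, $T$, and upper bounds for $\sigma$ and $\|E\|_\infty$. We also have the usual estimates $\|K*u\|_\infty\le C|u|_7$ and $\|\nabla K*u\|_\infty\le C(1+|u|_7)\log(2+|\nabla u|_7)$.

Apply \eqref{maxp} to $f$ and to its derivatives. For $m\ge7$, the quantity $y=|\nabla f|_m$ satisfies $y\le C+C\int y\log(2+y)$. The inequalities for higher derivatives are linear in the top order. Hence the local solution in $\cS$, obtained by iteration, continues with controlled seminorms as long as its field stays bounded.

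Let $f$ be this solution. Let $f'$ be a solution with diffusivity $\sigma'$ and bounded field $E'$. Then $u=f'-f$ solves the linear equation with coefficients $E',\sigma'$ and source $(\sigma'-\sigma)\Delta_vf-(K*u)\cdot\nabla_vf$. By \eqref{maxp} and Gronwall's lemma, $|u_t|_7\le C|\sigma'-\sigma|$. For $\sigma'=\sigma$ this gives uniqueness and, by the quoted theorem, existence on $[0,T]$. For $\sigma'$ close to $\sigma$, it shows that $\|E'_t-E_t\|_\infty$ cannot reach $1$. The seminorms of $f^{\sigma'}$ are therefore locally bounded in $\sigma'$, and continuity follows by interpolation.
\end{proof}

We omit the superscript $\sigma$ when no confusion can arise. Let $P_{s,t}$ be the transition operators of
\begin{equation}\label{linsde}
dX_t=V_t\,dt,\qquad dV_t=E_t(X_t)\,dt+\sqrt{2\sigma}\,dB_t .
\end{equation}
They preserve Lebesgue measure, and $\la f_t,\phi\ra=\la f_0,P_{0,t}\phi\ra$. The linearization of \eqref{vpfp} acts on test functions by
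\[
L_t\phi=v\cdot\nabla_x\phi+E_t\cdot\nabla_v\phi+\sigma\Delta_v\phi+\cK_t\phi,\qquad
\cK_t\phi(x)=\int K(x-y)\cdot(\phi\nabla_vf_t)(y,w)\,dy\,dw .
\]
Its propagator is defined by $U_{s,t}\phi=P_{s,t}\phi+\int_s^tP_{s,u}\cK_uU_{u,t}\phi\,du$.

\begin{lemma}\label{l:prop}
The operators $P_{s,t}$ and $U_{s,t}$ are bounded on each $C_b^j$, uniformly in $s\le t$ and locally uniformly in $\sigma\ge0$. For $\phi\in C_b^{10}$, the map $s\mapsto U_{s,t}\phi$ is $C^1$ in $H^{5,5}$, with derivative $-L_sU_{s,t}\phi$. The formula
\begin{equation}\label{Gamma}
\la(\Gamma^\sigma Y)_t,\phi\ra=\la Y_t,\phi\ra+\int_0^t\la Y_s,L_sU_{s,t}\phi\ra\,ds
\end{equation}
defines a bounded operator $\Gamma^\sigma:C([0,T],\cH)\to C([0,T],H^{-14})$, which is norm continuous in $\sigma$.
\end{lemma}

\begin{proof}
All spatial derivatives of $E$ are bounded. So the derivatives of the flow of \eqref{linsde} are bounded by deterministic constants, which gives the bound on $P$. The operator $\cK_t$ is bounded on $C_b^j$, since derivatives can be moved onto $\phi\nabla_vf_t$. The Volterra series then gives the bound on $U$, and $U_{s,t}\phi$ solves the backward equation. The series also shows that the derivatives of $U_{s,t}\phi$ of order at most $9$ are continuous in $(s,t)$, locally uniformly in $z$ and uniformly for $\|\phi\|_{C^{10}}\le1$.

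The operator $L_s$ maps $C_b^7$ boundedly into $H^{5,5}$. Together with dominated convergence, this gives the statements for fixed $\sigma$. Finally, the term $v\cdot\nabla_x$ cancels in $L^{\sigma'}_s-L^\sigma_s$. By Lemma~\ref{l:pde}, this difference tends to $0$ as an operator from $C_b^{j+2}$ to $C_b^j$ when $\sigma'\to\sigma$. By Duhamel's formula $U^{\sigma'}-U^\sigma\to0$ from $C_b^{10}$ to $C_b^7$, and the continuity of $\Gamma^\sigma$ follows.
\end{proof}

\subsection{Main results}
Put $\nu_t=\mu^N_t-f_t^{\sigma_N}$. For $t<\zeta_N$, It\^o's formula and \eqref{vpfp} give
\begin{equation}\label{evol}
d\la\nu_t,\phi\ra=\la\nu_t,L^{\sigma_N}_t\phi\ra\,dt+Q_t(\nabla_v\phi)\,dt+\frac{\sqrt{2\sigma_N}}N\sum_i\nabla_v\phi(Z^i_t)\cdot dB^i_t,
\end{equation}
where the quadratic term and its norm are
\[
Q_t(g)=\la\nu_t,\,g\cdot K*\nu_t\ra,\qquad \|Q_t\|_*=\sup\big\{|Q_t(g)|:\ \|g\|_{C^9}\le1\big\}.
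\]
We set $\eta^N=\sqrt N\nu$ on $\{\zeta_N>T\}$, and $\eta^N=0$ otherwise.

\medskip
\paragraph{Assumptions.} Below, $\kappa>0$ is a small absolute constant, fixed in the proof.

\smallskip
Assumption $\A_1$. The $Z_0^i$ are independent with density $f_0\in\cS$.

\smallskip
Assumption $\A_2$. We have $\sigma_N\to\sigma\in[0,\infty)$, and $\sigma_N\ge N^{-\kappa}$ for large $N$.

\medskip
Any constant positive diffusivity satisfies $\A_2$. Our first result gives the order of the fluctuations and shows that their equation is asymptotically linear.

\begin{proposition}\label{p:unif}
Under $\A_1,\A_2$, there are events $\Omega_N\subset\{\zeta_N>T\}$ with $\Pb(\Omega_N^c)\le CN^{-\kappa/4}$ such that
\[
\E\Big[\sup_{t\le T}\|\eta^N_t\|_{-14};\,\Omega_N\Big]\le C,\qquad
\E\Big[\sqrt N\int_0^T\|Q_t\|_*\,dt;\,\Omega_N\Big]\le CN^{-1/30}.
\]
\end{proposition}

Let $\eta_0$ and $(\cW_t)$ be independent centered Gaussian fields with covariances
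\begin{equation}\label{cov}
\begin{aligned}
\E\,\la\eta_0,\phi\ra\la\eta_0,\psi\ra&=\la f_0,\phi\psi\ra-\la f_0,\phi\ra\la f_0,\psi\ra,\\
\E\,\la\cW_t,\phi\ra\la\cW_s,\psi\ra&=2\sigma\int_0^{t\wedge s}\la f^\sigma_u,\nabla_v\phi\cdot\nabla_v\psi\ra\,du .
\end{aligned}
\end{equation}

\begin{theorem}\label{main}
Let $\beta\in\R$ and $T>0$ be arbitrary. Under $\A_1,\A_2$, the sequence $(\eta^N)$ converges in law in $C([0,T],H^{-14})$ to the centered Gaussian process
\begin{equation}\label{limit}
\la\eta_t,\phi\ra=\la\eta_0,U^\sigma_{0,t}\phi\ra+\int_0^t\la d\cW_s,U^\sigma_{s,t}\phi\ra .
\end{equation}
This is the mild solution of
\[
\partial_t\eta+v\cdot\nabla_x\eta+E^\sigma\cdot\nabla_v\eta+(K*\eta)\cdot\nabla_vf^\sigma
=\sigma\Delta_v\eta+\operatorname{div}_v\big(\sqrt{2\sigma f^\sigma}\,\dot w\big),
\]
where $\dot w$ is an $\R^3$-valued space-time white noise.
\end{theorem}

\begin{remark}
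For $\sigma=0$ the limit solves the linearized Vlasov--Poisson equation with Gaussian initial data, as in \cite{BH} for smooth forces. The centering must remain $f^{\sigma_N}$, since $f^{\sigma_N}-f^0$ is in general of order $\sigma_N\gg N^{-1/2}$. The deterministic system, $\sigma_N=0$, is not covered. We have not optimized $\kappa$ or the Sobolev index.
\end{remark}

\section{Tightness}\label{s:tight}

In this section $f,E,P,L,U$ correspond to the diffusivity $\sigma_N$, and $N$ is large. We take $\kappa\le10^{-4}$ and set
\[
R=N^\kappa,\qquad r=N^{-1}R^{-3/2},\qquad \eps=N^{-1/400},\qquad q=\frac1\kappa,\qquad p=\frac q{q-1}.
\]
Thus $R^{-1}\le\sigma_N\le C$. Let $\lambda_0,\lambda_1,\lambda_2,\lambda_3$ be the largest powers of $2$ not exceeding
\[
N^{1/300},\qquad N^{3/13},\qquad N^{1/3},\qquad N^{3/5},
\]
respectively.

Constants $C$ may depend on $\kappa$ and on the data, but not on $N$ or on the time variables. We write $a\preceq b$ if $a\le CR^{c}b$ for an \emph{absolute} exponent $c$, which in particular does not depend on $\kappa$. For example, $\log N\preceq1$ and $\sigma_N^{-1}\preceq1$. Only finitely many exponents $c$ occur, and $\kappa$ is chosen small in terms of them. The symbol $\ngl$ denotes a quantity that is $O(N^{-m})$ for every $m$. An event of probability $\ngl$ is called negligible.

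\subsection{Preliminary estimates}
Let
\[
\Omega_0=\Big\{\max_i|Z_0^i|\le R^{1/50},\quad \min_{i\ne j}|X^i_0-X^j_0|\ge N^{-1}\Big\}.
\]
A union bound gives $\Pb(\Omega_0^c)\le C/N$. Put $\tau=0$ on $\Omega_0^c$. On $\Omega_0$, let $\tau$ be the first time in $[0,T]$ at which
\begin{equation}\label{tau}
\max_i|Z^i_t|\ge R,\qquad\text{or}\qquad\min_{i\ne j}|X^i_t-X^j_t|\le r,\qquad\text{or}\qquad\|\nu_t\|_{-14}\ge N^{-2/5},
\end{equation}
with $\tau=\infty$ if there is no such time. Then $\tau\wedge T<\zeta_N$, and $\tau$ is symmetric in the particles.

We first bound the far field. Test $\nu_t$ against $(y,w)\mapsto K_{\le\lambda_0}(x-y)\chi(w/R)$. The mass of $f_t$ outside $B_R$ is $\ngl$, so \eqref{kernels} gives, for $t<\tau$,
\begin{equation}\label{far}
\|K_{\le\lambda_0}*\nu_t\|_\infty\le CR^{3/2}\lambda_0^{15}N^{-2/5}+\ngl\le CN^{-1/3}.
\end{equation}

Let $\rho^k_t$ be the sub-probability density of $(Z^1_t,\dots,Z^k_t)$ on $\{t<\tau\}$, and put $\rho^{N+1}=0$. Before $\tau$, the system agrees with one that has a smooth divergence free drift. So $\rho^N_t\le\|f_0\|_\infty^N$. Hence each $\rho_t^k$ is supported in $B_R^k$ and is bounded, by a constant that may depend on $N$. Let $\rho^k_{\rm in}\le f_0^{\otimes k}$ be the density of $(Z^1_0,\dots,Z^k_0)$ on $\Omega_0$.

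Put $\widetilde W(x)=W_{>\lambda_0}(x)(1-\chi(4x/r))$ and $\widetilde K=-\nabla\widetilde W$. These functions are smooth, with bounded derivatives. We have $\widetilde K=K_{>\lambda_0}$ outside $B_r$, and
\begin{equation}\label{Wt}
N^{-1}|\widetilde W(x)|\le C\min\big\{(N|x|)^{-1},R^{3/2}\big\}.
\end{equation}
The \emph{reference process} of $k$ particles is the diffusion with generator
\[
\sum_{i\le k}\Big(v_i\cdot\nabla_{x_i}+\Big[E_t(x_i)+\frac1N\sum_{j\le k}\widetilde K(x_i-x_j)\Big]\cdot\nabla_{v_i}+\sigma_N\Delta_{v_i}\Big).
\]
Its transition operators $P^k_{s,t}$ preserve Lebesgue measure, and $P^1=P$. We write $\bz=(z_1,\dots,z_k)$, with the Euclidean norm.

\begin{proposition}\label{p:marg}
For $1\le k\le N$ we have $\|\rho^k_t\|_q\le C^k$. Moreover, for every nonnegative $\psi\in L^p(\R^{6k})$,
\begin{equation}\label{pert}
\int\psi\rho^k_t\le\int(P^k_{0,t}\psi)\,\rho^k_{\rm in}+C_k\,\eps\,\|\psi\|_p .
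\end{equation}
\end{proposition}

\begin{proof}
Let $0\le\psi\in C_c^\infty(\R^{6k})$ with $\|\psi\|_p=1$. The function $\phi_s=P^k_{s,t}\psi$ is nonnegative, smooth and rapidly decreasing. Since the drift is divergence free, integrating the equation for $(\phi_s+\delta)^p-\delta^p$ and letting $\delta\downarrow0$ gives
\[
\|\phi_s\|_p^p+\sigma_Np(p-1)\int_s^t\!\!\int_{\{\phi_u>0\}}\phi_u^{p-2}|\nabla_v\phi_u|^2\,d\bz\,du\le1 .
\]
Note that $\nabla_v\phi_u=0$ where $\phi_u=0$. By H\"older's inequality, for every Borel set $S$,
\begin{equation}\label{energy}
\sigma_N\int_0^t\|\1_S\nabla_v\phi_s\|_p^2\,ds\le q\,\sup_{s\le t}\|\1_S\phi_s\|_p^{2-p}\le q .
\end{equation}

For $s<\tau$ and $i\le k$, the force $F^i_s$ differs from the force of the reference process by
\[
(K_{\le\lambda_0}*\nu_s)(X^i_s)-(K_{>\lambda_0}*f_s)(X^i_s)+\frac1N\sum_{j>k}K_{>\lambda_0}(X^i_s-X^j_s).
\]
The first two terms are bounded by $C/\lambda_0$, by \eqref{far} and \eqref{kernels}. For the third we use exchangeability and
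\[
\int|K_{>\lambda_0}(x_i-y)|\,\rho^{k+1}_s(\bz,y,w)\,dy\,dw\le CR^3\lambda_0^{-1+3\kappa}\|\rho^{k+1}_s(\bz,\cdot)\|_q .
\]
Our choice of parameters gives $CR^3\lambda_0^{-1+3\kappa}\le\eps\sqrt{\sigma_N}$. Apply It\^o's formula to $\phi_s(Z^1_s,\dots,Z^k_s)$ on $\Omega_0$, up to time $t\wedge\tau$. Discard the nonnegative contribution of $\{\tau\le t\}$ to the terminal value. This gives the mild inequality
\begin{equation}\label{mildk}
\int\psi\rho^k_t\le\int\phi_0\rho^k_{\rm in}
+\eps\sqrt{k\sigma_N}\int_0^t\!\!\int\big(\rho_s^k(\bz)+\|\rho_s^{k+1}(\bz,\cdot)\|_q\big)|\nabla_v\phi_s(\bz)|\,d\bz\,ds .
\end{equation}
Put $y_k(t)=\|\rho^k_t\|_q^2$ and $a=\|f_0\|_q^2$. Use \eqref{energy} and take the supremum over $\psi$ to get
\[
y_k(t)\le2a^k+4q\eps^2k\int_0^t(y_k+y_{k+1})\,ds,\qquad 1\le k\le N .
\]
This is a finite linear system with nonnegative coefficients, and the $y_k$ are bounded. Once $4q\eps^2(1+ae^T)\le1$, the functions $2a^ke^{kt}$ form a supersolution. So $y_k(t)\le2a^ke^{kt}$. Inserting this in \eqref{mildk} gives \eqref{pert} for smooth $\psi$, and then for all $\psi$ by density.
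\end{proof}

Next we show that the first two conditions in \eqref{tau} rarely stop the system. The argument does not use the sign of the potential.

\begin{proposition}\label{p:exit}
The probability that $\Omega_0$ occurs, that $\tau\le T$, and that one of the first two conditions in \eqref{tau} holds at time $\tau$, is at most $CR^{-1/4}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the reference process.} Fix $k$, let $\ell\ge R^{4/5}$, and start the reference process at any time from a point with $|\bz|\le\ell$. We claim that, outside a negligible event, it stays in $\{|\bz|\le C_0\ell\}$ until time $T$, where $C_0\ge1$ depends only on $T$. Put
\[
\mathcal E=\tfrac12|\bz|^2+\frac1N\sum_{i<j\le k}\widetilde W(x_i-x_j)+\ell^2 .
\]
By \eqref{Wt}, $\frac12(|\bz|^2+\ell^2)\le\mathcal E\le\frac12(|\bz|^2+3\ell^2)$ for large $N$. The pair forces cancel in It\^o's formula:
\[
d\mathcal E=\sum_{i\le k}\big(x_i\cdot v_i+E_t(x_i)\cdot v_i+3\sigma_N\big)dt+\sqrt{2\sigma_N}\sum_{i\le k}v_i\cdot dB^i .
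\]
So $d\log\mathcal E\le2\,dt+dM$, where $M$ is a martingale with $\la M\ra_T\le C\ell^{-2}$. Since $\Pb(\sup M>1)\le e^{-\ell^2/C}$, the claim follows.

\emph{Step 2: large positions and velocities.} Put $m_k(\ell)=\sup_t\|\1_{\{|\bz|>\ell\}}\rho^k_t\|_q$. In \eqref{mildk}, take $\psi$ supported in $\{|\bz|>C_0\ell\}$, and let $S=\{|\bz|\le\ell\}$. By Step 1 and H\"older's inequality, $\phi_s\le\ngl\,(P^k_{s,t}\psi^p)^{1/p}$ on $S$. Hence $\|\1_S\phi_s\|_p=\ngl$.

The density $\rho^k_{\rm in}$ is supported in $S$. Split the last integral of \eqref{mildk} between $S$ and $S^c$, and apply \eqref{energy} to each part. We obtain
\[
m_k(C_0\ell)\le\ngl+C_k\,\eps\,\big(m_k(\ell)+m_{k+1}(\ell)\big).
\]
Iterate this $n$ times and use Proposition~\ref{p:marg}. This gives $m_1(C_0^nR^{4/5})\le C_n\eps^n$ for each fixed $n$. Therefore $\sup_t\Pb(|Z^1_t|>R/2,\ t<\tau)=\ngl$.

Let $\theta\ge0$ be smooth, equal to $0$ on $B_{1/2}$ and to $1$ outside $B_1$. Before $\tau$ we have $|F^1|\le Cr^{-2}$. So It\^o's formula for $\theta(Z^1/R)$ gives
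\[
\Pb\big(\Omega_0,\ \tau\le T,\ |Z^1_\tau|\ge R\big)\le Cr^{-2}\int_0^T\Pb(|Z^1_t|>R/2,\ t<\tau)\,dt=\ngl .
\]

\emph{Step 3: close encounters.} We claim that
\begin{equation}\label{close}
\Pb\big(|X^1_t-X^2_t|\le2r,\ t<\tau\big)\le Cr^3R^{7/4}.
\end{equation}
Apply \eqref{pert} with $k=2$ to the indicator of $\{|x_1-x_2|\le2r\}\cap B_R^2$. The error term is at most $C\eps(r^3R^9)^{1-\kappa}\le C\eps r^3R^{13}\le Cr^3$. It remains to treat the reference process started from $\rho^2_{\rm in}$. Its density is at most $\|f_0\|_\infty^2$ at all times.

Put $\ell=R^{4/5}$ and $b=R^{1/50}$, and consider the pair energy
\[
e=\tfrac14|v_1-v_2|^2+N^{-1}\widetilde W(x_1-x_2).
\]
Initially $|e|\le Cb^2$, by \eqref{Wt} and the definition of $\Omega_0$. Moreover,
\[
de=\tfrac12(v_1-v_2)\cdot\big[(E_t(x_1)-E_t(x_2))\,dt+\sqrt{2\sigma_N}\,d(B^1-B^2)\big]+3\sigma_N\,dt,
\]
and $v_1+v_2$ has a bounded drift. By Step 1 and the exponential martingale inequality, outside a negligible event we have
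\[
|v_1-v_2|\le C\ell,\qquad|e|\le C\ell b,\qquad|z_1+z_2|\le Cb .
\]
For given $x_1-x_2$, the first two conditions confine $v_1-v_2$ to a spherical shell of volume at most $C\ell^2b$. So the set where these three conditions and $|x_1-x_2|\le2r$ hold has volume at most $Cr^3\ell^2b^7\le Cr^3R^{7/4}$. This proves \eqref{close}.

On $\Omega_0$ the initial distances exceed $2r$, and relative speeds are at most $2R$ before $\tau$. A pair that reaches distance $r$ has thus spent a time at least $r/(2R)$ within distance $2r$. By \eqref{close} and Markov's inequality, the probability that some pair does so is at most
\[
CN^2\,\frac Rr\,r^3R^{7/4}=CR^{-1/4}.\qedhere
\]
\end{proof}

\subsection{Decomposition of the fluctuations}
We collect the initial fluctuation and the stopped martingale in one process,
\[
\la Y^N_t,\phi\ra=\sqrt N\la\nu_0,\phi\ra+\sqrt{\frac{2\sigma_N}N}\sum_i\int_0^{t\wedge\tau}\nabla_v\phi(Z^i_s)\cdot dB^i_s .
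\]
By \eqref{parseval}, $Y^N$ is a continuous $\cH$-valued martingale. Use \eqref{evol} with the time dependent test function $U_{s,t}\phi$, for $\phi\in H^{14}$. The linear drift cancels. Integrating the stochastic convolution by parts in $s$, we get
\begin{equation}\label{mild}
\sqrt N\la\nu_t,\phi\ra=\la(\Gamma^{\sigma_N}Y^N)_t,\phi\ra+\sqrt N\int_0^tQ_s(\nabla_vU_{s,t}\phi)\,ds,\qquad t\le\tau\wedge T .
\end{equation}
By continuity, almost surely this holds for all such $t$ and $\phi$. Lemma~\ref{l:prop} then gives
\begin{equation}\label{remainder}
\sup_{t\le\tau\wedge T}\big\|\sqrt N\nu_t-(\Gamma^{\sigma_N}Y^N)_t\big\|_{-14}\le C\sqrt N\int_0^{\tau\wedge T}\|Q_s\|_*\,ds .
\end{equation}

\subsection{Main estimates in dual spaces}

\begin{proposition}\label{p:Y}
We have $\E\sup_t\|Y^N_t\|_\cH^2\le C$, and
\begin{equation}\label{tail}
\lim_{m\to\infty}\limsup_{N\to\infty}\sum_{a>m}\E\sup_t\la Y^N_t,e_a\ra^2=0 .
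\end{equation}
\end{proposition}

\begin{proof}
For $m\ge0$, Doob's inequality bounds the sum by
\[
C\la f_0,\Pi_m\ra+C\int_0^T\E[\Pi_m(Z^1_t);t<\tau]\,dt .
\]
Apply \eqref{pert} with $k=1$ and $\psi=\Pi_m\1_{B_R}$. The integrand is then at most $\la f_t,\Pi_m\ra+C\eps R^{16}$, and $\eps R^{16}\to0$. Both claims follow from \eqref{parseval}, Lemma~\ref{l:pde} and dominated convergence.
\end{proof}

The following bound is the central estimate of the paper. It is proved in Section~\ref{s:quad}.

\begin{proposition}\label{p:Q}
Uniformly in $t\le T$, we have $\E[\|Q_t\|_*;\,t<\tau]\preceq N^{-7/13}$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:unif}]
Since $\frac7{13}-\frac12=\frac1{26}$, Proposition~\ref{p:Q} gives, for $\kappa$ small,
\begin{equation}\label{Qint}
\E\,\sqrt N\int_0^{\tau\wedge T}\|Q_s\|_*\,ds\le CN^{-1/30}.
\end{equation}
By \eqref{remainder}, Lemma~\ref{l:prop} and Proposition~\ref{p:Y}, it follows that $\E\sup_{t\le\tau\wedge T}\sqrt N\|\nu_t\|_{-14}\le C$. So the third condition in \eqref{tau} stops the system with probability at most $CN^{-1/10}$. Together with Proposition~\ref{p:exit}, this gives $\Pb(\tau\le T)\le CN^{-\kappa/4}$. We take $\Omega_N=\{\tau>T\}$.
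\end{proof}

\subsection{Tightness results}

\begin{theorem}\label{t:tight}
The sequence $(Y^N)$ is tight in $C([0,T],\cH)$, and
\begin{equation}\label{equiv}
\sup_{t\le T}\|\eta^N_t-(\Gamma^\sigma Y^N)_t\|_{-14}\longrightarrow0\quad\text{in probability.}
\end{equation}
In particular, $(\eta^N)$ is tight in $C([0,T],H^{-14})$.
\end{theorem}

\begin{proof}
For fixed $a$, the martingale $\la Y^N,e_a\ra$ has an initial value bounded in $L^2$ and a uniformly Lipschitz bracket. It is therefore tight, by Kolmogorov's criterion. By \eqref{tail}, $Y^N$ is uniformly approximated by its finite dimensional projections, so it is tight as well. The convergence \eqref{equiv} follows from \eqref{remainder}, \eqref{Qint}, $\Pb(\tau\le T)\to0$ and $\|\Gamma^{\sigma_N}-\Gamma^\sigma\|\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:Q}}\label{s:quad}
For a random variable $\xi$ we write $[\xi]_{a,t}=\E[|\xi|^a;t<\tau]^{1/a}$. Before $\tau$, all forces are bounded by a power of $N$. Negligible events therefore contribute $\ngl$ to the moments below.

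Proposition~\ref{p:marg} lets us compute expectations as if the marginals were bounded. Indeed, let $k\le4$ and $0\le\Phi\le N^{10}$. Since $\|\Phi\|_p\le\|\Phi\|_\infty^\kappa\|\Phi\|_1^{1-\kappa}$,
\begin{equation}\label{rule}
\int_{B_R^k}\Phi\preceq a\ \text{ and }\ a\ge N^{-10}\quad\Longrightarrow\quad\E[\Phi(Z^1_t,\dots,Z^k_t);t<\tau]\preceq a .
\end{equation}
It also excludes large local densities.

\begin{lemma}\label{l:schur}
Let $H\ge0$ be a deterministic symmetric kernel on $B_R\times B_R$, with $H\preceq N$ and $\sup_z\int_{B_R}H(z,z')\,dz'\preceq1$. For each $t$, on $\{t<\tau\}$ and outside a negligible event,
\[
\max_i\frac1N\sum_jH(Z^i_t,Z^j_t)\preceq1,\qquad
\frac1{N^2}\sum_{i,j}a_ia_jH(Z^i_t,Z^j_t)\preceq\frac1N\sum_ia_i^2\quad\text{for all }a\in\R^N .
\]
\end{lemma}

\begin{proof}
After division by $CR^c$, we may assume $H\le N$ and $\int_{B_R}H\,dz'\le1$. Expand the $m$-th power of $N^{-1}\sum_{j\ne1}H(Z^1_t,Z^j_t)$, and bound each repeated factor by $N$. Its expectation on $\{t<\tau\}$ is at most
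\[
C_m\sum_{k\le m}\int\prod_{j=2}^{k+1}H(z_1,z_j)\,\rho^{k+1}_t\le C_m\sum_{k\le m}N^{k\kappa}R^6\le C_mR^{m+6}.
\]
Since $m$ is arbitrary, this average exceeds $R^2$ only on a negligible event. The diagonal term is at most $1$, so a union bound gives the first claim. The second follows from $2a_ia_j\le a_i^2+a_j^2$.
\end{proof}

We next state the gradient bound for the kinetic semigroup.

\begin{lemma}\label{l:grad}
Let $\psi$ be a fixed Schwartz function, let $1\le\lambda\le N$, and let $g\in C_b^\infty(\R^6)$ with $\|g\|_{C^1}\le1$. For $y\in\R^3$ put $\phi_y(z)=\psi_\lambda(y-x)g(z)$ and $\Phi_y=|\nabla_vP_{s,t}\phi_y|$. Then, with $h=t-s$,
\begin{equation}\label{grad}
\Phi_y(z)\preceq\frac{\lambda^3}{\sqrt h},\qquad\int\Phi_y(z)\,dy\preceq\frac1{\sqrt h},\qquad\int_{B_R}\Phi_y(z)\,dz\preceq\frac1{\sqrt h}.
\end{equation}
Moreover, $\int\Phi_y(z)^2\,dy\preceq\lambda^3\min\{\lambda^2,h^{-1}\}$.
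\end{lemma}

\begin{proof}
Let $Z=(X,V)$ solve \eqref{linsde} with $Z_s=z$. For a unit vector $\mathsf e\in\R^3$, put
\[
\gamma(u)=\frac{(u-s)(t-u)^2}{h^2}\,\mathsf e,\qquad \alpha_u=\frac{\gamma''(u)-\nabla E_u(X_u)\gamma(u)}{\sqrt{2\sigma_N}} .
\]
Perturb the initial velocity in the direction $\mathsf e$, and the Brownian path in the direction $\int_s^\cdot\alpha$. The resulting first variation of $Z$ is $(\gamma,\gamma')$, which vanishes at time $t$. Integration by parts on Wiener space therefore gives
\[
\mathsf e\cdot\nabla_vP_{s,t}\phi(z)=-\E\Big[\phi(Z_t)\int_s^t\alpha_u\cdot dB_u\Big],\qquad\int_s^t|\alpha_u|^2du\le\frac C{\sigma_Nh}.
\]
Hence $\Phi_y(z)\le(\sigma_Nh)^{-1/2}\,\E[|\psi_\lambda(y-X_t)|\,\Xi]$, where $\Xi\ge0$ has uniformly Gaussian tails. The first two bounds in \eqref{grad} follow.

For $z\in B_R$, the event $\{\Xi>R\}\cup\{|V_t|>2R\}$ is negligible. On its complement we use the invariance of Lebesgue measure,
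\[
\int P_{s,t}\big(|\psi_\lambda(y-x)|\1_{\{|v|\le2R\}}\big)\,dz\le CR^3,
\]
which gives the third bound. The first two bounds give $\int\Phi_y^2\,dy\preceq\lambda^3/h$. Finally, differentiating the flow gives $\Phi_y\le CP_{s,t}|\nabla\phi_y|$, and so $\int\Phi_y^2\,dy\le C\lambda^5$.
\end{proof}

We can now control the fluctuations at all scales above the interparticle distance.

\begin{lemma}\label{l:meso}
Let $\psi$ and $g$ be as in Lemma~\ref{l:grad}, and let $1\le\lambda\le\lambda_2$. Uniformly in $t$,
\begin{align}
\big[\,\|\psi_\lambda*(g\nu_t)\|_{L^2(\R^3)}\big]_{2,t}&\preceq(\lambda^3/N)^{1/2}+N^{-1/3},\label{meso}\\
\big[F^1_t-E_t(X^1_t)\big]_{3/2,t}&\preceq N^{-1/3}.\label{force}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: splitting the force.} Put
\[
G_t=\sum_{\lambda_0<\lambda\le\lambda_2}K_\lambda*\nu_t,\qquad\Theta=\sup_t\big[\,\|G_t\|_2\big]_{2,t}<\infty,\qquad
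J(x)=\frac{\1_{\{|x|\ge r\}}}{|x|^2\la\lambda_2x\ra^4}.
\]
Then $\|J\|_1\le CN^{-1/3}$ and $\|J\|_2^2\le C/r\preceq N$. By \eqref{kernels} and \eqref{far}, for $s<\tau$,
\begin{equation}\label{split}
|F^i_s-E_s(X^i_s)|\le CN^{-1/3}+|G_s(X^i_s)|+Cb^i_s,\qquad b^i_s=\frac1N\sum_{j\ne i}J(X^i_s-X^j_s).
\end{equation}
Since $G_s=\Psi_{\lambda_2}*G_s$, for any $a\in\R^N$ we have
\[
\Big|\frac1N\sum_ia_iG_s(X^i_s)\Big|^2\le\|G_s\|_2^2\,\frac1{N^2}\sum_{i,j}|a_ia_j|\,\big(|\Psi_{\lambda_2}|*|\Psi_{\lambda_2}|\big)(X^i_s-X^j_s).
\]
The kernel on the right satisfies the assumptions of Lemma~\ref{l:schur}. By duality, outside a negligible event,
\begin{equation}\label{sample}
\frac1N\sum_i|G_s(X^i_s)|^2\preceq\|G_s\|_2^2 .
\end{equation}

\emph{Step 2: the mild formula.} We have $\psi_\lambda*(g\nu_t)(y)=\la\nu_t,\phi_y\ra$. On $\{t<\tau\}$, It\^o's formula gives
\begin{align*}
\la\nu_t,\phi_y\ra={}&\la\nu_0,P_{0,t}\phi_y\ra+\frac{\sqrt{2\sigma_N}}N\sum_i\int_0^{t\wedge\tau}\nabla_vP_{s,t}\phi_y(Z^i_s)\cdot dB^i_s\\
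&+\int_0^{t\wedge\tau}\frac1N\sum_i\big(F^i_s-E_s(X^i_s)\big)\cdot\nabla_vP_{s,t}\phi_y(Z^i_s)\,ds .
\end{align*}
We estimate the three terms in $L^2(\Pb\otimes dy)$. By independence, the squared norm of the first is at most $\|\psi_\lambda\|_2^2/N=C\lambda^3/N$. By Lemma~\ref{l:grad}, the squared norm of the second is
\[
\preceq\frac{\lambda^3}N\int_0^T\min\{\lambda^2,h^{-1}\}\,dh\preceq\frac{\lambda^3}N .
\]
For the third term, fix $s<t$ and put $H(z,z')=(t-s)\int\Phi_y(z)\Phi_y(z')\,dy$. By \eqref{grad}, $H\preceq\lambda^3\le N$ and $\int_{B_R}H\,dz'\preceq1$. Also,
\[
\Big\|\frac1N\sum_ia_i\Phi_y(Z^i_s)\Big\|_{L^2(dy)}=\frac{|a|_H}{\sqrt{t-s}},\qquad\text{where}\quad|a|_H^2=\frac1{N^2}\sum_{i,j}a_ia_jH(Z^i_s,Z^j_s).
\]
We apply this to each of the three terms in \eqref{split}. For the first two, Lemma~\ref{l:schur} and \eqref{sample} give $[\,|a|_H]_{2,s}\preceq N^{-1/3}+\Theta$. For the last,
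\[
|b_s|_H^2=\frac1{N^4}\sum_{i\ne k}\sum_{j\ne l}J(X^i_s-X^k_s)\,J(X^j_s-X^l_s)\,H(Z^i_s,Z^j_s).
\]
We use \eqref{rule}. When the four indices are distinct, we integrate first in $z_k,z_l$ and then in $z_j$. When there are three or two distinct indices, we bound $H$ by its supremum. This gives
\[
\E\big[|b_s|_H^2;s<\tau\big]\preceq N^{-2/3}+\frac{\lambda^3}N\,N^{-2/3}+\frac{\lambda^3}{N^2}\,N\preceq N^{-2/3}+\frac{\lambda^3}N .
\]
Since $(t-s)^{-1/2}$ is integrable, Minkowski's inequality yields
\begin{equation}\label{meso0}
\big[\,\|\psi_\lambda*(g\nu_t)\|_2\big]_{2,t}\preceq(\lambda^3/N)^{1/2}+N^{-1/3}+\Theta .
\end{equation}

\emph{Step 3: closing the estimate.} Apply \eqref{meso0} with $g=1$ to the components of $K_\lambda=\lambda^{-1}\mathsf k_\lambda$, and sum over dyadic $\lambda\in(\lambda_0,\lambda_2]$. We get
\[
\Theta\preceq(\lambda_2/N)^{1/2}+N^{-1/3}+\lambda_0^{-1}\Theta .
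\]
For $\kappa$ small we have $R^c\lambda_0^{-1}\to0$, so the last term can be absorbed. Thus $\Theta\preceq N^{-1/3}$, and \eqref{meso} follows.

\emph{Step 4: the force.} By exchangeability and \eqref{sample}, $[G_t(X^1_t)]_{2,t}\preceq N^{-1/3}$. Write $d_j=|X^1_t-X^j_t|$ and $\omega_j=\la\lambda_2d_j\ra^{-4}$ for $j\ne1$. By H\"older's inequality,
\[
(b^1_t)^{3/2}\le N^{-3/2}\Big(\sum_j\omega_j\Big)^{1/2}\sum_j\omega_jd_j^{-3}\1_{\{d_j\ge r\}} .
\]
Lemma~\ref{l:schur} with $H=N\la\lambda_2(x-x')\ra^{-4}$ gives $\sum_j\omega_j\preceq1$ outside a negligible event. Moreover, $\int_{|x|\ge r}\la\lambda_2x\ra^{-4}|x|^{-3}dx\le C\log N$. So \eqref{rule} gives $\E[(b^1_t)^{3/2};t<\tau]\preceq N^{-1/2}$. Now \eqref{force} follows from \eqref{split}.
\end{proof}

By \eqref{meso}, frequency $\lambda$ contributes at most about $\lambda^2/N+N^{-2/3}$ to $Q_t$. This suffices only for $\lambda\ll N^{1/4}$. At higher frequencies we use a cancellation produced by the noise.

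\begin{lemma}\label{l:high}
Let $\lambda_1<\lambda\le\lambda_3$ be dyadic, and let $g$ be a vector field with $\|g\|_{C^1}\le1$. Then
\[
S=\frac1{N^2}\sum_{i\ne j}g(Z^i_t)\cdot K_\lambda(X^i_t-X^j_t)
\]
satisfies $[S]_{1,t}\preceq N^{-7/13}$, uniformly in $t$.
\end{lemma}

\begin{proof}
\emph{Step 1: auxiliary particles.} Put $h=R\lambda^{-2/3}$, so that $\lambda^{-1}\le h=o(1)$. We construct a $\sigma$-field $\mathcal G$, an event $A\in\mathcal G$ containing $\{t<\tau\}$, and variables $\widetilde Z^i$ on $A$. The construction is symmetric in the particles, and has the following properties.
\begin{enumerate}
\item[(a)] On $A$, the $\widetilde Z^i$ are independent given $\mathcal G$, and $\sup_x|\E[K_\lambda(x-\widetilde X^j)\,|\,\mathcal G]|=\ngl$.
\item[(b)] The rule \eqref{rule} holds for the $\widetilde Z^i$ on $A$, with $B_{3R}$ in place of $B_R$.
\item[(c)] The errors $\delta_i=|X^i_t-\widetilde X^i|+\lambda^{-1}|Z^i_t-\widetilde Z^i|$ satisfy $[\delta_i]_{3/2,t}\preceq h^2N^{-1/3}+h^{7/2}$.
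\end{enumerate}

Suppose first that $t<h$. Take $\mathcal G$ trivial and $A=\Omega$. Let $\widetilde Z^i$ be the value at time $t$ of the solution of \eqref{linsde} started from $Z^i_0$ and driven by $B^i$. These variables are independent with density $f_t$, which is bounded in $\cS$. This gives (a) and (b). Gronwall's lemma gives $\delta_i\le Ch\int_0^t|F^i_u-E_u(X^i_u)|\,du$, so (c) follows from \eqref{force}.

Suppose now that $t\ge h$. Put $s=t-h$ and $A=\{s<\tau\}$, and let $\mathcal G$ be the $\sigma$-field of the past up to time $s$. Let $\widetilde Z^i$ be the state at time $t$ of a particle started from $Z^i_s$ at time $s$, driven by $\sqrt{2\sigma_N}\,dB^i$ and by the $\mathcal G$-measurable force
\[
\widetilde F^i_u=E_u\big(X^i_s+(u-s)V^i_s\big).
\]
Given $\mathcal G$, the position $\widetilde X^j$ is Gaussian with covariance $\frac23\sigma_Nh^3I$. The Fourier transform of $K_\lambda$ vanishes on $B_{\lambda/2}$, and $\sigma_Nh^3\lambda^2\ge R^2$. So the conditional expectation in (a) is at most $C\lambda^2e^{-R^2/12}$.

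Next, $\widetilde Z^i$ is a deterministic function of $Z^i_s$ plus an independent Gaussian vector. This function has differential $I+O(h)$, so it is a diffeomorphism of $\R^6$ with Jacobian between $1/2$ and $2$. Hence the marginals of the $\widetilde Z^i$ on $A$ satisfy $L^q$ bounds as in Proposition~\ref{p:marg}. Also, $|\widetilde Z^i|\le3R$ outside a negligible event. This gives (b).

Finally, put $I_i=\int_s^t|F^i_u-E_u(X^i_u)|\,du$ and $B^i_*=\sup_{s\le u\le t}|B^i_u-B^i_s|$. For $s\le u\le t<\tau$,
\[
|X^i_u-X^i_s-(u-s)V^i_s|\le Ch\,(I_i+h+B^i_*).
\]
Since $E$ is Lipschitz,
\[
\delta_i\le Ch\int_s^t|F^i_u-\widetilde F^i_u|\,du\le ChI_i+Ch^3(h+B^i_*),
\]
and (c) follows from \eqref{force}.

\emph{Step 2: the auxiliary sum.} Put $D_{ij}=g(\widetilde Z^i)\cdot K_\lambda(\widetilde X^i-\widetilde X^j)$ and $\widetilde S=N^{-2}\sum_{i\ne j}D_{ij}$. By (a), $\E[D_{ij}D_{kl};A]=\ngl$ when the four indices are distinct. For the other terms we take absolute values and use (b), with $\|K_\lambda\|_1\le C/\lambda$ and $\|K_\lambda\|_2^2\le C\lambda$. Hence
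\[
\E[\widetilde S^2;A]\preceq N^{-1}\lambda^{-2}+N^{-2}\lambda\le CN^{-7/5}.
\]

\emph{Step 3: comparison.} Put $w(x)=\lambda^3\la\lambda x\ra^{-4}$. Then $|K_\lambda|\le C\lambda^{-1}w$, and
\[
|K_\lambda(x)-K_\lambda(x')|\le C|x-x'|\,\big(w(x)+w(x')\big).
\]
The second bound follows from the mean value theorem if $|x-x'|\le\lambda^{-1}$, and from the first bound otherwise. Therefore
\[
|S-\widetilde S|\le\frac CN\sum_i\delta_i\,(n_i+\widetilde n_i),\qquad n_i=\frac1N\sum_{j\ne i}w(X^i_t-X^j_t),
\]
where $\widetilde n_i$ is defined in the same way from the $\widetilde X^j$. We have $\int w^k\le C\lambda^{3(k-1)}$. Expanding the cubes and using \eqref{rule} and (b), we get
\[
\E[n_i^3+\widetilde n_i^3;t<\tau]\preceq1+\lambda^3/N+(\lambda^3/N)^2 .
\]
H\"older's inequality and (c) now give
\[
[S-\widetilde S]_{1,t}\preceq\big(\lambda^{-4/3}N^{-1/3}+\lambda^{-7/3}\big)\big(1+\lambda^2N^{-2/3}\big).
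\]
For $N^{3/13}\le\lambda\le N^{3/5}$, the four products are at most $N^{-25/39}$, $N^{-7/13}$, $N^{-3/5}$ and $N^{-2/3}$. With Step 2, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:Q}]
We first prove that, for every deterministic vector field $g\in C_b^\infty$,
\begin{equation}\label{Qg}
[Q_t(g)]_{1,t}\preceq N^{-7/13}\|g\|_{C^2}.
\end{equation}
Assume $\|g\|_{C^2}\le1$. In the definition of $Q_t$, write $K=K_{\le\lambda_0}+\sum_{\lambda_0<\lambda\le\lambda_3}K_\lambda+K_{>\lambda_3}$. Call the resulting terms $Q_{\le\lambda_0}$, $Q_\lambda$ and $Q_{>\lambda_3}$. There are $O(\log N)$ of them, so it suffices to bound each one.

\emph{Frequencies up to $\lambda_0$.} We have
\[
Q_{\le\lambda_0}=\int(K_{\le\lambda_0}*\nu_t)\cdot\big(\Psi_{\lambda_0}*(g\nu_t)\big)\,dx .
\]
For $t<\tau$, the region $|x|>2R$ contributes $\ngl$. On $B_{2R}$ we use \eqref{far}, the Cauchy--Schwarz inequality and \eqref{meso}. This gives $[Q_{\le\lambda_0}]_{1,t}\preceq N^{-2/3}$.

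\emph{Frequencies $\lambda_0<\lambda\le\lambda_1$.} Here $Q_\lambda=\lambda^{-1}\int(\mathsf k_\lambda*\nu_t)\cdot(\Psi_\lambda*(g\nu_t))\,dx$. By \eqref{meso},
\[
[Q_\lambda]_{1,t}\preceq\lambda^2/N+N^{-2/3}\le2N^{-7/13}.
\]

\emph{Frequencies $\lambda_1<\lambda\le\lambda_3$.} Since $K_\lambda$ is odd,
\begin{equation}\label{Qlam}
Q_\lambda=S-\la\mu^N_t,g\cdot K_\lambda*f_t\ra+\la\nu_t,K_\lambda*(gf_t)\ra,
\end{equation}
with a scalar product in the last convolution. The kernel $K_\lambda$ has vanishing moments. The functions $\int f_t\,dv$ and $\int gf_t\,dv$ are bounded in $C_b^2(\R^3)$. So the last two terms are $O(\lambda^{-3})=O(N^{-9/13})$. The first term is bounded by Lemma~\ref{l:high}.

\emph{Frequencies above $\lambda_3$.} Use \eqref{Qlam} with $K_{>\lambda_3}$ in place of $K_\lambda$, and take absolute values. We have $\|K_{>\lambda_3}\|_1\le CN^{-3/5}$, and mutual distances exceed $r$ before $\tau$. So \eqref{rule} gives $[Q_{>\lambda_3}]_{1,t}\preceq N^{-3/5}$. This completes the proof of \eqref{Qg}.

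It remains to take the supremum over $g$. Let $\|g\|_{C^9}\le1$. Let $\theta_R=\theta(\cdot/R)$, where $\theta$ is now a smooth function equal to $1$ on $B_1$ and supported in $B_2$. For $t<\tau$ all particles lie in $B_R$, so
\[
|Q_t((1-\theta_R)g)|\le C\sup_y\int_{|z|\ge R}|K(x-y)|f_t(z)\,dz=\ngl .
\]
The Fourier transform of $\theta_Rg$ is bounded by $CR^6\la\xi\ra^{-9}$. Let $(\mathsf e_l)$ be the canonical basis of $\R^3$. By Fourier inversion,
\[
\|Q_t\|_*\le\ngl+CR^6\sum_{l=1}^3\int_{\R^6}\la\xi\ra^{-9}\,\big|Q_t(e^{\mathrm i\xi\cdot z}\mathsf e_l)\big|\,d\xi .
\]
We conclude by \eqref{Qg}, because $\la\xi\ra^{-7}$ is integrable on $\R^6$.
\end{proof}

\section{Characterization of the limit}\label{s:limit}

By \eqref{equiv}, it remains to identify the limit of $Y^N$.

\subsection{Convergence of $(Y^N)_{N\ge1}$}

\begin{proposition}\label{p:conv}
The sequence $(Y^N)$ converges in law in $C([0,T],\cH)$ to $Y=\eta_0+\cW$, where $\eta_0$ and $\cW$ are the independent Gaussian fields defined by \eqref{cov}.
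\end{proposition}

\begin{proof}
By Theorem~\ref{t:tight}, it suffices to identify the finite dimensional distributions. Fix $\phi_0,\dots,\phi_m\in C_c^\infty$ and times $t_1,\dots,t_m$. Put
\[
M_t=\sum_{l=1}^m\la Y^N_{t\wedge t_l}-Y^N_0,\phi_l\ra,\qquad g_s=\sum_{l=1}^m\1_{\{s\le t_l\}}\nabla_v\phi_l .
\]
The bracket $\la M\ra_T=2\sigma_N\int_0^{T\wedge\tau}\la\mu^N_s,|g_s|^2\ra\,ds$ is uniformly bounded. By Proposition~\ref{p:unif} and Lemma~\ref{l:pde}, it converges in probability to
\[
b=2\sigma\int_0^T\la f^\sigma_s,|g_s|^2\ra\,ds .
\]
The process $\exp(\mathrm iM+\frac12\la M\ra)$ is a bounded martingale, so
\[
\E\exp\big(\mathrm i\la Y^N_0,\phi_0\ra+\mathrm iM_T+\tfrac12\la M\ra_T\big)=\E\exp\big(\mathrm i\la Y^N_0,\phi_0\ra\big).
\]
By the classical central limit theorem, the right side tends to $\exp(-\frac12\operatorname{Var}_{f_0}\phi_0)$. Hence
\[
\E\exp\big(\mathrm i\la Y^N_0,\phi_0\ra+\mathrm iM_T\big)\longrightarrow\exp\big(-\tfrac12\operatorname{Var}_{f_0}\phi_0-\tfrac12b\big).
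\]
This is the joint characteristic function of the independent fields in \eqref{cov}.
\end{proof}

\subsection{Convergence of $(\eta^N)_{N\ge1}$}

\begin{proof}[Proof of Theorem~\ref{main}]
The operator $\Gamma^\sigma$ is continuous. By Proposition~\ref{p:conv} and \eqref{equiv}, $\eta^N$ converges in law in $C([0,T],H^{-14})$ to the centered Gaussian process $\eta=\Gamma^\sigma(\eta_0+\cW)$. Since $L^\sigma_sU^\sigma_{s,t}\phi=-\partial_sU^\sigma_{s,t}\phi$, an integration by parts in \eqref{Gamma} gives
\[
\la\eta_t,\phi\ra=\la\eta_0,U^\sigma_{0,t}\phi\ra+\int_0^t\la d\cW_s,U^\sigma_{s,t}\phi\ra,
\]
which is \eqref{limit}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} F. Bouchut, Existence and uniqueness of a global smooth solution for the Vlasov--Poisson--Fokker--Planck system in three dimensions, \emph{J. Funct. Anal.} 111 (1993), 239--258.

\bibitem{BH} W. Braun, K. Hepp, The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles, \emph{Comm. Math. Phys.} 56 (1977), 101--113.

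\bibitem{BJS} D. Bresch, P.-E. Jabin, J. Soler, A new approach to the mean-field limit of Vlasov--Fokker--Planck equations, arXiv:2203.15747.

\bibitem{DJ1} M. Duerinckx, P.-E. Jabin, Correlation estimates for Brownian particles with singular interactions, arXiv:2510.01507.

\bibitem{DJ2} M. Duerinckx, P.-E. Jabin, A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations, arXiv:2608.04104.

\bibitem{DJ3} M. Duerinckx, P.-E. Jabin, Singular mean-field limits for fluctuations around equilibrium, arXiv:2605.28979.

\bibitem{FP} M. Feistl-Held, P. Pickl, On the mean-field limit for the Vlasov--Poisson system, arXiv:2504.01471.

\bibitem{FW} X. Feng, Z. Wang, Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations, arXiv:2609.08640.

\bibitem{FM} B. Fernandez, S. M\'el\'eard, A Hilbertian approach for fluctuations on the McKean--Vlasov model, \emph{Stochastic Process. Appl.} 71 (1997), 33--53.

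\bibitem{FoPr} N. Fournier, J. Printems, Absolute continuity for some one-dimensional processes, \emph{Bernoulli} 16 (2010), 343--360.

\bibitem{GW} A. Guillin, F.-Y. Wang, Degenerate Fokker--Planck equations: Bismut formula, gradient estimate and Harnack inequality, \emph{J. Differential Equations} 253 (2012), 20--40.

\bibitem{HZZ} Z. Hao, X. Zhang, X. Zhao, Quantitative propagation of chaos and fluctuations for kinetic McKean--Vlasov SDEs with singular interaction kernels, arXiv:2607.13379.

\bibitem{HPV} M. Hauray, E. Pardoux, Y. V. Vuong, Central limit theorem for a spatial stochastic epidemic model with mean field interaction, arXiv preprint, December 2022.

\bibitem{HLP} H. Huang, J.-G. Liu, P. Pickl, On the mean-field limit for the Vlasov--Poisson--Fokker--Planck system, \emph{J. Stat. Phys.} 181 (2020), 1915--1965.

\bibitem{JW1} N. Jiang, J. Wu, Quantitative propagation of chaos in total variation for unregularized Vlasov--Riesz--Fokker--Planck systems, arXiv:2609.23709.

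\bibitem{JW2} N. Jiang, J. Wu, Quantitative propagation of chaos for the repulsive Vlasov--Riesz--Fokker--Planck equation with rough initial data, arXiv:2610.40422.

\bibitem{LaPi} D. Lazarovici, P. Pickl, A mean field limit for the Vlasov--Poisson system, \emph{Arch. Ration. Mech. Anal.} 225 (2017), 1201--1231.

\bibitem{LP} P.-L. Lions, B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system, \emph{Invent. Math.} 105 (1991), 415--430.

\bibitem{WZ} Z. Wang, X. Zhao, Uniform partition-function estimates for Coulomb modulated energy at all positive temperatures, arXiv:2609.00867.

\bibitem{WZZ} Z. Wang, X. Zhao, R. Zhu, Gaussian fluctuations for interacting particle systems with singular kernels, \emph{Arch. Ration. Mech. Anal.} 247 (2023).

\end{thebibliography}

\end{document}
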